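\documentclass[11pt,reqno]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,mathtools}
\usepackage[letterpaper,centering,textwidth=5.95in,textheight=8.65in]{geometry}
\usepackage[hidelinks]{hyperref}

\newcommand{\D}{\mathcal D}
\newcommand{\cL}{\mathcal L}
\newcommand{\p}{\mathfrak p}
\newcommand{\Nm}{\mathrm N}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\Irr}{\operatorname{Irr}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\ord}{\operatorname{ord}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title[A POWER SAVING FOR THE LEAST CHEBOTAREV PRIME]
{A POWER SAVING IN THE LINNIK EXPONENT OF THE CHEBOTAREV DENSITY THEOREM}
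\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{document}

\begin{abstract}
Let $K/k$ be a Galois extension of number fields with group $G$. We prove unconditionally that every conjugacy class of $G$ is the Frobenius class of a prime of norm at most
\[
 \bigl(D_Kn_K^{n_K}\bigr)^{c|G|^{-\delta}},
\]
where $c,\delta>0$ are absolute constants. For $G=S_n$ or $A_n$ the exponent may be taken to be $c\,5^n/\sqrt{n!}$. For large $n$ this improves the exponent $500e^{-n/4}$ obtained for $S_n$ by Cho, Lemke Oliver and Zaman. The proof shows that any one or two zeros of $\zeta_K$ already belong to Hecke $L$-functions over a single subfield of index at least a fixed power of $|G|$. For symmetric groups the subfield is found by removing long rows and columns from Young diagrams with the Bernstein creation formula. Clifford theory and the classification of finite simple groups reduce the general case to symmetric and nilpotent groups. As an intermediate result, the zero-free region of $\zeta_K$ is widened in the discriminant aspect by a power of $|G|$.
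\end{abstract}

\maketitle

\section{Introduction}

Let $K/k$ be a Galois extension of number fields with group $G\ne1$. For a number field $F$, write $n_F$ for its degree over $\mathbb Q$ and $D_F$ for the absolute value of its discriminant. Each prime $\p$ of $k$ that is unramified in $K$ determines a Frobenius class in $G$, and by the Chebotarev density theorem every conjugacy class $C$ arises in this way. Let $P(C)$ be the least norm of an unramified prime of $k$ that has degree one over $\mathbb Q$ and Frobenius class $C$.

The generalized Riemann hypothesis implies $P(C)\ll(\log D_K)^2$ \cite{LO}. Following Cho, Lemke Oliver and Zaman \cite{CLOZ}, call $\alpha(G,C)$ a \emph{Linnik exponent} if
\[
 P(C)\ll_{|G|,n_k,\varepsilon}D_K^{\alpha(G,C)+\varepsilon}
\]
for all extensions with group $G$. We are concerned with the following question. Can one prove, with no hypothesis on zeros or on Artin $L$-functions, that the Linnik exponent of every class decays like a power of $|G|$?

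Lagarias, Montgomery and Odlyzko \cite{LMO} showed that an absolute constant is admissible, and Kadiri, Ng and Wong \cite{KNW} obtained the value $16$. The method of Weiss \cite{Weiss}, as refined by Thorner and Zaman \cite{TZ17,TZ19}, gives $1042/|A|$ for any abelian subgroup $A$ that meets $C$; see \cite[\S2.1]{CLOZ}. This is small only when the elements of $C$ lie in large abelian subgroups. For the identity class, Ge, Milinovich and Pollack \cite{GMP} obtained the exponent $1/2$.

The closest earlier work is \cite{CLOZ}. For the rational class of an element of order $q$ in any finite group, its authors obtain the exponent $2^{\omega(q)-1}/q$, where $\omega(q)$ is the number of prime divisors of $q$. For symmetric groups they prove much more: the exponent $500e^{-n/4}$ is admissible for every class of $S_n$. They also express the hope that exponents for other groups can be improved unconditionally \cite[\S\S2.3 and 2.5]{CLOZ}. Even $e^{-n/4}$ is of size $|G|^{-o(1)}$, so these results leave the question above unanswered for $S_n$ as well. We answer it for all groups. Put
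\[
 \D=D_Kn_K^{n_K}.
\]

\begin{theorem}[Main theorem]
There are absolute constants $c,\delta>0$ such that, for every Galois extension $K/k$ with group $G\ne1$ and every conjugacy class $C$ of $G$,
\[
 P(C)\le\D^{\,c|G|^{-\delta}}.
\]
If $G$ is $S_n$ or $A_n$, then
\[
 P(C)\le\D^{\,c\,5^n/\sqrt{n!}}.
\]
\label{thm:main}
\end{theorem}

The improvement concerns the worst class of a large group. We have not computed $c$ or $\delta$, and particular classes can admit better bounds. For example, \cite{CLOZ} gives an exponent of order $n2^n/n!$ for the $n$-cycles. For recent bounds that depend on the size of the class, see the discussion in \cite{Banks}. The first assertion of Theorem~\ref{thm:main} depends on the classification of finite simple groups, and the second does not.

The proof separates into a statement about finite groups and a statement about zeros. They are connected by the virtual characters introduced by Heilbronn \cite{Heilbronn} and studied by Stark \cite{Stark} and by Foote and Murty \cite{FM}. We write $\theta_H$ for the restriction of $\theta$ to $H$.

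\begin{definition}
A virtual character $\theta$ of a finite group $G$ is a \emph{Heilbronn character} if $\langle\theta_H,\psi\rangle\ge0$ for every subgroup $H$ and every linear character $\psi$ of $H$. Put
\[
 \nu_\theta(H)=\sum_{\psi\text{ linear}}\langle\theta_H,\psi\rangle.
\]
Let $\tau(G)$ be the largest integer with the following property: whenever $j\in\{1,2\}$ and $\theta$ is a Heilbronn character of $G$ with $\theta(1)\ge j$, some subgroup $H$ satisfies $|H|\ge\tau(G)$ and $\nu_\theta(H)\ge j$.
\end{definition}

\begin{theorem}[Linear constituents on large subgroups]
There is an absolute constant $\delta_0>0$ such that $\tau(G)\ge|G|^{\delta_0}$ for every finite group $G$. Moreover,
\[
 \tau(S_n)\ge y(n):=(e\sqrt3)^{-n}\sqrt{n!}.
\]
\label{thm:group}
\end{theorem}

\begin{theorem}[Zeros and primes]
There are absolute constants $c',c''>0$ such that $\zeta_K$ has at most one zero, counted with multiplicity, in the region
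\[
 \Re s>1-\frac{c'\,\tau(G)}{\log\bigl(\D(|\Im s|+3)^{n_K}\bigr)},
\]
and such that $P(C)\le\D^{\,c''(\log|G|)/\tau(G)}$ for every class $C$.
\label{thm:analytic}
\end{theorem}

Here is how the parts fit together. The orders of the Artin $L$-functions at a zero of $\zeta_K$ form a Heilbronn character. A linear constituent on $H$ makes that point a zero of a Hecke $L$-function over $K^H$, whose conductor is at most $D_K^{2/|H|}$. Zero-free regions and density estimates for these small conductors can therefore be transferred to $\zeta_K$. The subgroup $H$ depends on the zero and need not meet $C$. The case $j=2$ is needed because each subfield could otherwise contribute its own exceptional real zero.

For $S_n$, the starting point is that every Young diagram has a row or a column of length at least $\sqrt n$. The Bernstein formula converts this into a linear constituent on some $S_a$ with $a\ge\sqrt n$, and iteration produces a Young subgroup of order $\sqrt{n!}$, up to an exponential factor. For a general group there are two regimes. If large alternating composition factors account for most of $\log|G|$, we apply the result for symmetric groups to one chief factor at a time. Otherwise $G$ has a nilpotent subgroup whose order is at least a fixed power of $|G|$.

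Section~\ref{sec:heilbronn} contains the basic properties of Heilbronn characters, and Section~\ref{sec:symmetric} treats symmetric groups. Section~\ref{sec:estimates} supplies two structural estimates, which are applied to arbitrary groups in Section~\ref{sec:general}. Sections~\ref{sec:zeros} and~\ref{sec:completion} contain the analytic argument. Section~\ref{sec:limits} gives upper bounds for $\tau(G)$. From now on, all implied constants are absolute and $j\in\{1,2\}$.

\section{Heilbronn characters and normal subgroups}
\label{sec:heilbronn}

We use \cite{Isaacs} for standard character theory. The restriction of a Heilbronn character is a Heilbronn character, so
\begin{equation}
 \tau(G)\ge\tau(G_1)\qquad(G_1\le G).
 \label{eq:monotone}
\end{equation}

Suppose that $Z\trianglelefteq G$ and that $\lambda$ is a $G$-invariant linear character of $Z$. The \emph{component of $\theta$ over $\lambda$} is
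\[
 \theta^\lambda=\sum_{\substack{\chi\in\Irr(G)\\ \chi_Z=\chi(1)\lambda}}\langle\theta,\chi\rangle\chi.
\]
The next lemma is a relative form of the argument in \cite[Theorem~3]{Stark}.

\begin{lemma}[Components of small degree]
Let $\theta$ be a Heilbronn character of $G$, let $Z$ and $\lambda$ be as above, and put $r=\langle\theta_Z,\lambda\rangle$.
\begin{enumerate}
\item One has $|\theta^\lambda(g)|\le r$ for all $g\in G$. If $Z\le H\le G$ and $\psi$ is a linear character of $H$ extending $\lambda$, then $\langle\theta_H,\psi\rangle\le r$.
\item If $r=1$, then $\theta^\lambda$ is a linear character $\phi$ of $G$ extending $\lambda$, and $\langle\theta_H,\phi_H\rangle=1$ whenever $Z\le H\le G$.
\end{enumerate}
\label{lem:component}
\end{lemma}

\begin{proof}
We have $\theta^\lambda(1)=r$, and $\langle\theta_H,\psi\rangle=\langle(\theta^\lambda)_H,\psi\rangle$ for every pair $(H,\psi)$ as in (1). Since $\langle Z,g\rangle/Z$ is cyclic, all irreducible characters of $\langle Z,g\rangle$ over $\lambda$ are linear. The restriction of $\theta^\lambda$ to this subgroup is therefore a sum of $r$ linear characters. This proves the pointwise bound, and the bound for the inner product follows.

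If $r=1$, then $\theta^\lambda$ is a virtual character of degree $1$ and norm at most $1$. It is thus a linear character, and (2) follows.
\end{proof}

\begin{lemma}[One character or two]
Let $\theta$ be a Heilbronn character of $G$, and let $Y\trianglelefteq G$. Suppose that a set of $G$-invariant linear characters of $Y$ has total multiplicity at least $j$ in $\theta_Y$. Then either one of them has multiplicity at least $j$, or $\nu_\theta(G)\ge j$.
\label{lem:one-or-two}
\end{lemma}

\begin{proof}
If the first alternative fails, then $j=2$ and two distinct members of the set have multiplicity $1$. By Lemma~\ref{lem:component}(2), they extend to distinct linear constituents of $\theta$.
\end{proof}

\begin{lemma}[Nilpotent groups]
If $N$ is nilpotent, then $\tau(N)\ge|N|^{1/2}$. If $N$ is abelian, then $\tau(N)=|N|$.
\label{lem:nilpotent}
\end{lemma}

\begin{proof}
Every irreducible character of $N$ is monomial, so a nonzero Heilbronn character $\theta$ is a genuine character. If all its constituents are linear, then $\nu_\theta(N)=\theta(1)$. Otherwise it has an irreducible constituent $\Ind_H^N\psi$ with $\psi$ linear and $1<|N:H|\le|N|^{1/2}$. Mackey's formula then gives $\nu_\theta(H)\ge|N_N(H):H|\ge2$.
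\end{proof}

\section{Symmetric groups}
\label{sec:symmetric}

We first find one linear constituent on a symmetric subgroup of degree about $\sqrt n$, then a second one, and finally iterate.

\subsection{A long row or column}

For genuine characters the following lemma is immediate from the branching rule; compare \cite[Theorem~3.4]{BHKS}. For virtual characters the restrictions of different constituents may cancel, and we use the Bernstein formula instead. Hou \cite[\S5]{Hou} uses that formula to split off a row or column containing most of the boxes.

\begin{lemma}[One linear constituent]
If $r\ge1$ and $\theta$ is a nonzero Heilbronn character of $S_r$, then $\nu_\theta(S_a)\ge1$ for some $a$ with $\sqrt r\le a\le r$.
\label{lem:one}
\end{lemma}

\begin{proof}
Choose $\pi\vdash r$ with $\langle\theta,\chi^\pi\rangle\ne0$. The first row or the first column of $\pi$ has length at least $\sqrt r$. Multiplication by the sign character preserves both the Heilbronn property and $\nu_\theta$, so we may assume that $\pi=(b,\mu)$ with $b\ge\sqrt r$. The Bernstein creation formula \cite[Chapter~I, \S5]{Macdonald} reads
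\[
 s_{(b,\mu)}=\sum_{i=0}^{r-b}(-1)^ih_{b+i}\,e_i^\perp s_\mu.
\]
It expresses $\chi^\pi$ as an integral combination of characters
\[
 \Ind_{S_a\times S_{r-a}}^{S_r}(1\times\chi^\xi),\qquad a\ge b.
\]
One of these has nonzero inner product with $\theta$. For that value of $a$, the restriction of $\theta$ to $S_a\times S_{r-a}$ has a nonzero component over the trivial character of $S_a$. Lemma~\ref{lem:component}(1) gives $\langle\theta_{S_a},1\rangle\ge1$.
\end{proof}

\begin{lemma}[Two linear constituents]
If $n\ge2$ and $\theta$ is a Heilbronn character of $S_n$ with $\theta(1)\ge j$, then $\nu_\theta(S_a)\ge j$ for some $a$ with $\sqrt{n/3}\le a\le n$.
\label{lem:two}
\end{lemma}

\begin{proof}
Put $r=\lfloor n/2\rfloor\ge n/3$, and let $G_1,G_2$ be the symmetric groups on two disjoint $r$-element sets. Lemma~\ref{lem:one} gives a symmetric subgroup $Y_1\le G_1$ of degree at least $\sqrt r$ with $\nu_\theta(Y_1)\ge1$. We are finished unless $j=2$ and $\nu_\theta(Y_1)=1$.

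In that case let $\eta$ be the linear constituent of $\theta_{Y_1}$. Apply Lemma~\ref{lem:component}(2) to $Y_1\trianglelefteq Y_1\times G_2$. It gives a linear character $\phi$ of $G_2$ such that
\[
 \langle\theta_{Y_1\times J},\eta\times\phi_J\rangle=1\qquad(J\le G_2).
\]
Lemma~\ref{lem:component}(1), now applied to $J\trianglelefteq Y_1\times J$, gives $\langle\theta_J,\phi_J\rangle\ge1$. Hence $\theta'=\theta_{G_2}-\phi$ is again a Heilbronn character, and $\theta'(1)\ge1$. By Lemma~\ref{lem:one}, there is a symmetric subgroup $Y_2\le G_2$ of degree at least $\sqrt r$ with $\nu_{\theta'}(Y_2)\ge1$. Then $\nu_\theta(Y_2)\ge2$.
\end{proof}

\subsection{Large Young subgroups}

We state the result for products, because chief factors will require this form.

\begin{proposition}[Products of symmetric groups]
Let $\theta$ be a Heilbronn character of $S_{n_1}\times\cdots\times S_{n_t}$ with $\theta(1)\ge j$. There are Young subgroups $Y_i\le S_{n_i}$ such that
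\[
 |Y_i|\ge y(n_i)\quad(1\le i\le t),
 \qquad
 \nu_\theta(Y_1\times\cdots\times Y_t)\ge j.
\]
\label{prop:young}
\end{proposition}

\begin{proof}
We use induction on $\sum n_i$. If every $n_i\le1$, the trivial subgroup works. Otherwise assume $n=n_1\ge2$, and choose $a$ by applying Lemma~\ref{lem:two} to the restriction of $\theta$ to $S_n$. Since $a!\ge(a/e)^a\ge(e\sqrt3)^{-a}n^{a/2}$, we have
\begin{equation}
 a!\,y(n-a)\ge y(n).
 \label{eq:y-step}
\end{equation}
Put $R=S_{n-a}\times S_{n_2}\times\cdots\times S_{n_t}$. If $\nu_\theta(S_a\times R)\ge j$, then $S_a\times R$ is the required subgroup. If not, Lemma~\ref{lem:one-or-two} gives a linear character $\eta$ of $S_a$ of multiplicity at least $j$. Write the component of $\theta_{S_a\times R}$ over $\eta$ as $\eta\times\theta'$. For $J\le R$ and $\psi$ linear,
\[
 \langle\theta'_J,\psi\rangle=\langle\theta_{S_a\times J},\eta\times\psi\rangle.
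\]
Thus $\theta'$ is a Heilbronn character of $R$ with $\theta'(1)\ge j$, and $\nu_\theta(S_a\times J)\ge\nu_{\theta'}(J)$. The induction hypothesis for $\theta'$ and \eqref{eq:y-step} finish the proof.
\end{proof}

\section{Estimates for composition factors and linear groups}
\label{sec:estimates}

In a general group we shall discard certain chief factors by passing to subgroups. Two estimates control the cost. The first introduces a weight that measures what is discarded, and the second is used to remove abelian chief factors. Both use the theorem of Praeger and Saxl \cite{PS}: a primitive subgroup of $S_m$ that does not contain $A_m$ has order less than $4^m$.

For a finite simple group $T$, put
\[
 w(T)=
 \begin{cases}
 \min\{|T|,16^{m-2}\},&T\cong A_m,\ m\ge5,\\
 |T|,&\text{otherwise}.
 \end{cases}
\]
Let $w(G)$ be the product of the weights of the composition factors of $G$. Then $w(G)\le|G|$, and $w(G)=w(N)w(G/N)$ for $N\trianglelefteq G$. The second part of the next lemma is a standard Frattini argument; compare \cite{Pyber}.

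\begin{lemma}[Properties of the weight]
If $H\le G$, then $w(H)\le w(G)$. Moreover, $G$ has a nilpotent subgroup of order at least $w(G)^{b_0}$, where $b_0>0$ is absolute.
\label{lem:weight}
\end{lemma}

\begin{proof}
\smallskip\noindent\emph{Monotonicity.}
By intersecting $H$ with a composition series, we see that the inequality holds for $G$ if it holds for each composition factor. It is clear for a simple group with $w(T)=|T|$. It remains to treat $H<A_m$ when $w(A_m)=16^{m-2}$, and we use induction on $m$. Note that $w(S_a)\le2\cdot16^{a-2}$ for $a\ge2$.

If $H$ is intransitive, it lies in some $S_a\times S_{m-a}$, so $w(H)\le2\cdot16^{m-3}$. If it is transitive and imprimitive, it lies in $S_a\wr S_t$ with $m=at$ and $a,t\ge2$, so $w(H)\le2^{t+1}16^{m-t-2}$. If it is primitive, then $w(H)\le|H|<4^m$. Each bound is at most $16^{m-2}$.

\smallskip\noindent\emph{A solvable subgroup.}
There is an absolute $b>0$ such that every finite simple group $T$ has a Sylow subgroup of order at least $w(T)^b$. Indeed, a Sylow $2$-subgroup of $A_m$ has order at least $2^{(m-3)/2}$. A simple group of Lie type has a Sylow subgroup of order at least $|T|^{1/3}$ in its defining characteristic. Cyclic groups and the finitely many remaining groups cause no difficulty.

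We show by induction that $G$ has a solvable subgroup of order at least $w(G)^b$. Let $N$ be a minimal normal subgroup, and choose a Sylow subgroup $P$ of $N$ with $|P|\ge w(N)^b$. Let $S/N\le G/N$ be solvable of order at least $w(G/N)^b$. By the Frattini argument, $N_S(P)$ maps onto $S/N$. Let $X\le N_S(P)$ be minimal with this property. Then $X\cap N$ lies in the Frattini subgroup of $X$, so $X$ is solvable. Hence $XP$ is solvable, and its order is at least $|P||S/N|\ge w(G)^b$.

\smallskip\noindent\emph{A nilpotent subgroup.}
A solvable completely reducible linear group on a finite vector space $V$ has order at most $|V|^{9/4}$ \cite{Palfy,Wolf}. If $S$ is solvable, then $S/F(S)$ acts faithfully and completely reducibly on $F(S)/\Phi(S)$ by Gasch\"utz's theorem. Thus $|F(S)|\ge|S|^{1/4}$, and we may take $b_0=b/4$.
\end{proof}

Let $\mathcal A$ be the class of finite groups whose nonabelian composition factors are all alternating. We need the following consequence of the results of James \cite{James} and Wagner \cite{Wagner}. For $m$ larger than an absolute constant, every nontrivial irreducible module for $2.A_m$ over an algebraically closed field either has dimension at least $m(m-5)/4$ or is the fully deleted permutation module. The latter has dimension $m-1$ or $m-2$. Our treatment of primitive linear groups below follows a familiar pattern; compare \cite{LS}.

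\begin{lemma}[A basis with a small orbit]
There is an absolute constant $b_1$ with the following property. If $X\in\mathcal A$ acts completely reducibly on $V=\mathbb F_p^d$, where $d\ge1$, then $V$ has an unordered basis whose $X$-orbit has size at most $p^{b_1(2d-1)}$.
\label{lem:basis}
\end{lemma}

\begin{proof}
We take $b_1\ge4$ and use induction on $d$. If $V$ is reducible, take the union of bases of two complementary submodules. We may therefore assume that $V$ is irreducible and faithful.

\smallskip\noindent\emph{Imprimitive modules.}
Suppose that $X$ permutes the summands of $V=W_1\oplus\cdots\oplus W_t$, with $t\ge2$ minimal. The action on the summands is then primitive. Its kernel $X_0$ belongs to $\mathcal A$ and is completely reducible by Clifford's theorem.

If $X/X_0$ does not contain $A_t$, apply induction to $X_0$ on each $W_i$. The union of the resulting bases has an $X$-orbit of size at most $4^tp^{b_1(2d-t)}\le p^{b_1(2d-1)}$.

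If $X/X_0$ contains $A_t$, then the stabilizer $X_1$ of $W_1$ belongs to $\mathcal A$, and it is irreducible on $W_1$. Choose a basis $B_1$ of $W_1$ by induction, and choose $x_i\in X$ with $x_iW_1=W_i$. Every translate of $\bigcup_ix_iB_1$ meets $W_i$ in the image under $x_i$ of an $X_1$-translate of $B_1$. So the orbit has size at most $p^{b_1(2d-t)}$.

\smallskip\noindent\emph{The Fitting subgroup of a primitive group.}
Now suppose that $V$ is primitive, so that every normal subgroup acts homogeneously. We shall find an orbit of size $p^{O(d)}$ without using induction.

Let $A$ be a maximal abelian normal subgroup of $X$. It spans a field in $\operatorname{End}(V)$. Hence $A$ is cyclic, $|A|<p^d$, and $|X:C_X(A)|\le d$. Let $F$ and $E$ be the Fitting subgroup and the layer of $C_X(A)$. Maximality gives $Z(F)=A$, so $A$ is the centralizer of $FE$ in $C_X(A)$.

If $F$ had class $s\ge3$, then $A\gamma_{s-1}(F)$ would be a larger abelian normal subgroup. Thus $F'\le A$. Also $p\nmid|F|$, and an absolutely irreducible constituent of $V_F$ is faithful on $A$. Such a constituent has dimension $|F:A|^{1/2}$, so $q:=|F:A|\le d^2$. The group $F$ is generated by $A$ and at most $2\log_2d$ further elements. An automorphism that fixes $A$ pointwise preserves the $q$th power of each generator, and each coset of $A$ contains at most $q$ elements with a given $q$th power. There are consequently at most $d^{8\log_2d}$ such automorphisms. It follows that
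\[
 |X|\le p^{O(d)}|\Aut E|.
\]

\smallskip\noindent\emph{The layer.}
The group $E$ is a central product of quasisimple groups $L_1,\ldots,L_t$ with $L_i/Z(L_i)\cong A_{m_i}$. The absolutely irreducible constituents of $V_E$ are Galois conjugate, and hence faithful. Each is a tensor product of irreducible $L_i$-modules of dimensions $d_i\ge2$. Thus $\prod d_i\le d$, which gives $t\le\log_2d$ and $\sum d_i\le d$. Since $|\Aut E|\le t!\prod_i(2\cdot m_i!)$,
\[
 |X|\le p^{O(d)}\prod_im_i!.
\]

If the $i$th tensor factor is not the fully deleted permutation module, then $\log m_i!\ll d_i$ by the result quoted above. The deleted permutation modules with $d_i\le\sqrt d$ contribute $O(\sqrt d\log^2(2d))=O(d)$ to $\sum\log m_i!$. If these two cases cover every index, then $|X|\le p^{O(d)}$ and any basis will do.

Otherwise exactly one index $i$ remains. Then $|X:L_i|\le p^{O(d)}$. The restriction of $V$ to $L_i$ is a direct sum of copies of the fully deleted permutation module, because that module is defined over $\mathbb F_p$. In particular $L_i\cong A_m$ with $m=m_i\le d+2$. The deleted module has a basis given by the vectors $e_l-e_m$, where $l\le m-1$ if $p\nmid m$ and $l\le m-2$ if $p\mid m$. This basis is permuted by $A_{m-2}$. So $V$ has a basis whose stabilizer has index at most $m^2p^{O(d)}=p^{O(d)}$.
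\end{proof}

\section{Arbitrary finite groups}
\label{sec:general}

For $r=\lfloor m/2\rfloor-2$, one has $\log y(r)\sim\frac14m\log m$ as $m\to\infty$. We may therefore fix an absolute constant $m_0\ge20$ such that
\begin{equation}
 2^rm!\le y(r)^5\qquad(m\ge m_0).
 \label{eq:m0}
\end{equation}
Call $A_m$ \emph{large} if $m\ge m_0$.

\begin{proposition}[Induction over chief factors]
There is an absolute constant $\kappa>0$ with the following property. Let $\theta$ be a Heilbronn character of $G$, let $Z\trianglelefteq G$, and let $\lambda$ be a $G$-invariant linear character of $Z$ with $\langle\theta_Z,\lambda\rangle\ge j$. Then some subgroup $H$ with $Z\le H\le G$ satisfies
\begin{equation}
 \nu_\theta(H)\ge j,
 \qquad
 |H:Z|^8\ge\frac{|G:Z|}{w(G/Z)^\kappa}.
 \label{eq:chief}
\end{equation}
\label{prop:chief}
\end{proposition}

\begin{proof}
We use induction on $|G:Z|$, taking $H=G$ when $Z=G$. We describe two reductions and then show that one of them always applies.

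\smallskip\noindent\emph{Reduction I: shrinking $G$.}
Suppose that $Z\le G_1<G$ and
\[
 |G:G_1|\le\bigl(w(G/Z)/w(G_1/Z)\bigr)^\kappa.
\]
Then the subgroup supplied by induction for $(G_1,Z,\lambda)$ satisfies \eqref{eq:chief}.

\smallskip\noindent\emph{Reduction II: enlarging $Z$.}
Suppose that $Z<Y\le G$, that $|G:N_G(Y)|\le|Y:Z|^5$, and that the linear extensions of $\lambda$ to $Y$ have total multiplicity at least $j$ in $\theta_Y$. Choose at most two extensions with total multiplicity at least $j$, and let $G_1$ be their common stabilizer in $N_G(Y)$. There are at most $|Y:Z|$ extensions, so $|G:G_1|\le|Y:Z|^7$. That is,
\begin{equation}
 |G:Z|\le|Y:Z|^8\,|G_1:Y|.
 \label{eq:gain}
\end{equation}
By Lemma~\ref{lem:one-or-two}, either $\nu_\theta(G_1)\ge j$, or the induction hypothesis applies to $G_1$, $Y$, and one of the chosen extensions. In both cases there is $H$ with $Y\le H\le G_1$, $\nu_\theta(H)\ge j$, and $|H:Y|^8\ge|G_1:Y|\,w(G_1/Y)^{-\kappa}$. Lemma~\ref{lem:weight} gives $w(G_1/Y)\le w(G/Z)$, so \eqref{eq:chief} follows from \eqref{eq:gain}.

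\smallskip\noindent\emph{Nonabelian factors that are not large alternating groups.}
Suppose that $G$ has a chief factor $M/N=T_1\times\cdots\times T_t$ with $Z\le N$, where each $T_i$ is isomorphic to a nonabelian simple group $T$ that is not a large alternating group. A \emph{marking} is a set of isomorphisms $T\to T_i$, one for each $i$. The group $G$ permutes the $|\Aut T|^t$ markings. Let $G_1$ be the stabilizer of one of them.

An element of $M$ normalizes every $T_i$, so it fixes a marking only if it centralizes $M/N$. Hence $G_1\cap M=N$, and Lemma~\ref{lem:weight} gives $w(G_1/Z)\le w(G/Z)/w(T)^t$. Finite simple groups are generated by two elements, so $|\Aut T|\le|T|^2$. Also $|T|\le w(T)^{O(1)}$, since $m_0$ is fixed. Reduction I applies if $\kappa$ is large enough.

We may now assume that all nonabelian composition factors of $G/Z$ are large alternating groups. Let $N/Z$ be a minimal normal subgroup of $G/Z$. A bar will denote reduction modulo $\ker\lambda$, so that $\overline Z$ is cyclic and central in $\overline G$.

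\smallskip\noindent\emph{The case where $\overline N$ is abelian.}
All irreducible characters of $N$ over $\lambda$ are linear, and their total multiplicity in $\theta_N$ is $\langle\theta_Z,\lambda\rangle$. Reduction II applies with $Y=N$.

\smallskip\noindent\emph{The case where $N/Z$ is abelian and $\overline N$ is not.}
Here $V=N/Z$ is an irreducible module over some $\mathbb F_p$, and minimality gives $Z(\overline N)=\overline Z$. By Lemma~\ref{lem:basis}, $V$ has a basis $B$ whose stabilizer $G_0$ has index at most $|V|^{2b_1}$. Choose lifts $x_v\in\overline N$ of the vectors $v\in B$ in such a way that vectors in one $G_0$-orbit have conjugate lifts. The central element $x_v^p$ then depends only on the orbit of $v$.

Every $G_0$-conjugate of the set $\{x_v\}$ therefore contains, for each $v$, one lift of $v$ whose $p$th power is $x_v^p$. There are at most $p$ such lifts. Thus the stabilizer $G_1$ of this set has index at most $|V|$ in $G_0$. An element of $G_1\cap N$ centralizes each $x_v$, so $G_1\cap N=Z$. Consequently $w(G_1/Z)\le w(G/Z)/|V|$, and Reduction I applies if $\kappa\ge2b_1+1$.

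\smallskip\noindent\emph{The case where $N/Z$ is nonabelian.}
Write $N/Z=T_1\times\cdots\times T_t$ with $T_i\cong A_m$ and $m\ge m_0$. Then $\overline N$ is a central product of $\overline Z$ with $t$ groups, each isomorphic to $A_m$ or $2.A_m$. Put $s=\lfloor m/2\rfloor$ and $r=s-2$.

We first find a copy of $S_r$ in $A_m$ that lifts to $2.A_m$. Let $U\le2.A_m$ be the preimage of the alternating group on an $s$-element set, and let $g\in2.A_m$ move this set to a disjoint one. The groups $U$ and $U^g$ commute, because their commutator pairing is bimultiplicative and $A_s$ is perfect. So $u\mapsto uu^g$ is a homomorphism, and it kills the center of $2.A_m$. Its image is a lift of a diagonal copy of $A_s$, which contains $S_r$.

It follows that $\overline N$ contains $\overline Z\times R_1\times\cdots\times R_t$, where $R_i\cong S_r$ lifts this fixed subgroup of $A_m\cong T_i$. Let $M$ be the preimage of this product in $N$, and let $\widetilde\lambda$ be a linear extension of $\lambda$ to $M$. The component of $\theta_M$ over $\lambda$ is $\widetilde\lambda\theta'$ for a virtual character $\theta'$ of $M/Z\cong S_r^t$. For $Z\le J\le M$ and a linear character $\psi$ of $J/Z$,
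\[
 \langle\theta'_{J/Z},\psi\rangle=\langle\theta_J,\widetilde\lambda_J\psi\rangle.
\]
Hence $\theta'$ is a Heilbronn character with $\theta'(1)\ge j$. Proposition~\ref{prop:young} gives a product $Y/Z$ of Young subgroups such that $|Y:Z|\ge y(r)^t$ and the linear extensions of $\lambda$ to $Y$ have total multiplicity at least $j$.

Each $G$-conjugate of $Y/Z$ is a product of subgroups of the $T_i$. Its $i$th factor is the image of a Young subgroup of $S_r$ under one of the $m!$ isomorphisms $A_m\to T_i$. There are at most $2^r$ Young subgroups up to conjugacy. By \eqref{eq:m0},
\[
 |G:N_G(Y)|\le(2^rm!)^t\le|Y:Z|^5,
\]
and Reduction II applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:group}]
The bound for $S_n$ is the case $t=1$ of Proposition~\ref{prop:young}. For general $G$, Proposition~\ref{prop:chief} with $Z=1$ gives $|G|\le\tau(G)^8w(G)^\kappa$. Lemmas~\ref{lem:nilpotent} and~\ref{lem:weight}, together with \eqref{eq:monotone}, give $w(G)\le\tau(G)^{2/b_0}$. We may take $\delta_0=(8+2\kappa/b_0)^{-1}$.
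\end{proof}

\section{Zeros of the Dedekind zeta function}
\label{sec:zeros}

We write $\rho=\beta+i\gamma$ for a zero with $0<\beta<1$. Zeros are counted with multiplicity.

\subsection{Abelian extensions}

For an abelian extension $E/F$, put
\[
 Q_{E/F}=D_Fn_F^{n_F}\max_\psi\Nm\mathfrak f_\psi,
\]
where $\mathfrak f_\psi$ runs over the conductors of the characters of $\operatorname{Gal}(E/F)$. The following estimates are collected in \cite[\S3]{TZ19}. They build on work of Weiss \cite{Weiss}, Stark \cite{Stark}, and Thorner and Zaman \cite{TZ17}.

\begin{theorem}[Zeros of Hecke $L$-functions]
There are absolute constants $0<c_1\le1$ and $c_2,c_3\ge1$ such that the following statements hold for every abelian extension $E/F$.
\begin{enumerate}
\item The function $\zeta_E$ has at most one zero with
\[
 \beta>1-\frac{c_1}{\log\bigl(Q_{E/F}(|\gamma|+3)^{n_F}\bigr)}.
\]
If this exceptional zero $\beta_E$ exists, it is real and $1-\beta_E\gg Q_{E/F}^{-c_2}$.
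\item For $0<\sigma<1$ and $T\ge3$, the number of other zeros with $\beta>\sigma$ and $|\gamma|\le T$ is
\[
 \ll B_E(T)\bigl(Q_{E/F}T^{n_F}\bigr)^{c_3(1-\sigma)}.
\]
Here $B_E(T)=\min\{1,(1-\beta_E)\log(Q_{E/F}T^{n_F})\}$ if $\beta_E$ exists, and $B_E(T)=1$ otherwise.
\end{enumerate}
\label{thm:hecke}
\end{theorem}

We also use the following consequence of the local zero count in \cite[Lemma~2.2]{LMO}:
\begin{equation}
 \ord_\rho\zeta_K\ll1+(1-\beta)\log\bigl(D_K(|\gamma|+3)^{n_K}\bigr).
 \label{eq:multiplicity}
\end{equation}

Return to $K/k$, and define
\[
 m=\frac{n_K}{\tau(G)},\qquad
 Q=\D^{2/\tau(G)},\qquad
 \cL=\log Q,\qquad
 \cL(T)=\cL+m\log T.
\]
Since $\tau(G)\le|G|\le n_K$, we have
\begin{equation}
 m\ge1,\qquad \cL\ge2m\log n_K\ge2m\log|G|\ge m.
 \label{eq:L-lower}
\end{equation}

\begin{lemma}[Conductors over a subfield]
Let $H\le G$ with $|H|\ge\tau(G)$, and put $F=K^H$ and $E=K^{H'}$, where $H'$ is the commutator subgroup. Then $n_F\le m$ and $Q_{E/F}\le Q$.
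\label{lem:conductor}
\end{lemma}

\begin{proof}
We have $n_F=n_K/|H|$. Fix a prime of $F$, with ramification groups $H_0\ge H_1\ge\cdots$ in $H$. Its exponent in $\mathfrak f_\psi$ is at most $\sum_{H_i\ne1}|H_i|/|H_0|$. Its exponent in the relative discriminant $\mathfrak d_{K/F}$ is $|H|\sum_i(|H_i|-1)/|H_0|$. Hence $\mathfrak f_\psi^{|H|}$ divides $\mathfrak d_{K/F}^2$. The formula $D_K=D_F^{|H|}\Nm\mathfrak d_{K/F}$ now gives $D_F\Nm\mathfrak f_\psi\le D_K^{2/|H|}$, and the claim follows.
\end{proof}

\subsection{Transfer to the Galois extension}

For a zero $\rho$ of $\zeta_K$, put
\[
 \theta_\rho=\sum_{\chi\in\Irr(G)}\bigl(\ord_{s=\rho}L(s,\chi)\bigr)\chi.
\]
If $\psi$ is a linear character of $H\le G$, then Frobenius reciprocity identifies $\langle(\theta_\rho)_H,\psi\rangle$ with the order at $\rho$ of the Hecke $L$-function $L(s,\psi,K/K^H)$. Thus $\theta_\rho$ is a Heilbronn character, and
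\begin{equation}
 \theta_\rho(1)=\ord_\rho\zeta_K,
 \qquad
 \nu_{\theta_\rho}(H)=\ord_\rho\zeta_{K^{H'}}.
 \label{eq:orders}
\end{equation}

\begin{proposition}[The zero-free region]
The function $\zeta_K$ has at most one zero with $\beta>1-c_1/\cL(|\gamma|+3)$. If such a zero $\beta_1$ exists, it is real, $\theta_{\beta_1}$ is a real linear character $\chi_1$, and $1-\beta_1\gg Q^{-c_2}$. Moreover, $\beta_1$ is the exceptional zero of $K^{H'}/K^H$ for every $H$ with $|H|\ge\tau(G)$.
\label{prop:zero-free}
\end{proposition}

\begin{proof}
Suppose that the region contains a multiple zero $\rho$, or two distinct zeros $\rho$ and $\rho'$. Put $\theta=\theta_\rho$ or $\theta=\theta_\rho+\theta_{\rho'}$, respectively. Then $\theta(1)\ge2$, so $\nu_\theta(H)\ge2$ for some $H$ with $|H|\ge\tau(G)$. By \eqref{eq:orders}, the function $\zeta_{K^{H'}}$ has two zeros in the region. This contradicts Lemma~\ref{lem:conductor} and Theorem~\ref{thm:hecke}(1).

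If $\beta_1$ exists, it is therefore simple, and it is real by symmetry. Lemma~\ref{lem:component}(2) with $Z=1$ shows that $\theta_{\beta_1}$ is a linear character. This character is real because $L(s,\chi)$ and $L(s,\overline\chi)$ have equal orders at real points. By \eqref{eq:orders}, $\beta_1$ is a zero of every $\zeta_{K^{H'}}$, and it is exceptional when $|H|\ge\tau(G)$. The lower bound for $1-\beta_1$ follows on taking $H=G$.
\end{proof}

Put $B=(1-\beta_1)\cL$ if $\beta_1$ exists, and $B=1$ otherwise. Then
\begin{equation}
 Q^{-c_2}\ll B\le1.
 \label{eq:B}
\end{equation}

\begin{proposition}[Zero density]
Let $c_4=c_3+1$. For $T\ge3$,
\begin{equation}
 \sum_{\substack{\zeta_K(\rho)=0,\ \rho\ne\beta_1\\|\gamma|\le T}}
 e^{-2c_4(1-\beta)\cL(T)}
 \ll|G|^2B\log T.
 \label{eq:density}
\end{equation}
\label{prop:density}
\end{proposition}

\begin{proof}
Consider the characters $\Ind_H^G\psi$ with $\psi$ linear and $|H|\ge\tau(G)$. Choose among them a basis of their span, and let $H_1,\ldots,H_s$ be the corresponding subgroups. Then $s\le|G|$. By the definition of $\tau(G)$, no $\theta_\rho$ is orthogonal to this span. Hence every zero of $\zeta_K$ is a zero of some $\zeta_{E_i}$, where $E_i=K^{H_i'}$.

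If $\beta_1$ exists, it is the exceptional zero of each $E_i/K^{H_i}$, and \eqref{eq:L-lower} gives
\[
 B_{E_i}(T)\le(1-\beta_1)\cL(T)\ll B\log T.
\]
If it does not exist, then $B=1$, and each $E_i$ contributes at most one zero besides those counted in Theorem~\ref{thm:hecke}(2). In either case, the number of distinct points $\rho\ne\beta_1$ with $\beta>\sigma$ and $|\gamma|\le T$ is
\[
 \ll|G|B(\log T)e^{c_3(1-\sigma)\cL(T)}.
\]
By \eqref{eq:multiplicity}, each of them has multiplicity $\ll|G|e^{(1-\sigma)\cL(T)}$. The count with multiplicity is therefore $\ll|G|^2B(\log T)e^{c_4(1-\sigma)\cL(T)}$. Partial summation in $\sigma$ gives \eqref{eq:density}.
\end{proof}

\section{Completion of the proof}
\label{sec:completion}

It remains to insert these estimates into an explicit formula. As in \cite{Weiss,TZ19}, we use an iterated convolution as the weight. The factor $|G|^2$ in \eqref{eq:density} will cost only a factor $\log|G|$ in the exponent.

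\begin{proof}[Proof of Theorem~\ref{thm:analytic}]
The zero-free region is contained in Proposition~\ref{prop:zero-free}. For the bound on $P(C)$, let $A_0$ be a sufficiently large absolute constant, and put
\[
 A=A_0\log|G|,\qquad u=A\cL,\qquad x=e^u=Q^A,\qquad \ell=\lceil2c_4m\rceil+2.
\]
The implied constants below do not depend on $A_0$. By \eqref{eq:L-lower}, $8\ell/u\ll1/A$, and we may assume $8\ell/u\le1$.

\smallskip\noindent\emph{The weight.}
Let $f$ be the $\ell$-fold convolution of the uniform probability density on $[u/(2\ell),u/\ell]$. It is supported on $[u/2,u]$, and $0\le f\le1$. Its Laplace transform $W(z)=\int f(t)e^{-zt}\,dt$ satisfies $W(0)=1$ and
\begin{equation}
 |W(z)|\le e^{-u\Re z/2}\min\left\{1,\left(\frac{4\ell}{u|z|}\right)^{\ell}\right\}
 \qquad(\Re z\ge0).
 \label{eq:weight}
\end{equation}

\smallskip\noindent\emph{The explicit formula.}
Fix $g\in C$, and write
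\[
 \Phi(s)=-\sum_{\chi\in\Irr(G)}\overline{\chi(g)}\,\frac{L'}{L}(s,\chi)
 =\sum_{\p}\sum_{i\ge1}a(\p^i)\frac{\log\Nm\p}{\Nm\p^{is}}.
\]
By orthogonality, $0\le a(\p^i)\le|G|/|C|$. For unramified $\p$, the value $a(\p)$ is nonzero exactly when the Frobenius class is $C$.

Deuring's reduction expresses $\Phi$ as $-\sum_\psi\overline{\psi(g)}(L'/L)(s,\psi)$, where $\psi$ runs over the characters of $\langle g\rangle$. The product of these Hecke $L$-functions is $\zeta_K$. Their functional equations show that $\Phi(s)\ll\log(D_K(|\Im s|+3)^{n_K})$ on $\Re s=-1/2$, and that the residue of $\Phi$ at $0$ is $O(n_K)$; see \cite{LO,LMO}. Moving the line of integration in $\frac1{2\pi i}\int_{(2)}\Phi(s)W(1-s)\,ds$ to $\Re s=-1/2$ gives
\begin{equation}
\begin{aligned}
 S&:=\sum_{\p,i}a(\p^i)\frac{\log\Nm\p}{\Nm\p^i}f(\log\Nm\p^i)\\
 &=1-\sum_\rho\overline{\theta_\rho(g)}\,W(1-\rho)+O(x^{-1/2}\log\D).
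\end{aligned}
 \label{eq:explicit}
\end{equation}
In this formula $\rho$ runs over the distinct zeros of $\zeta_K$. Lemma~\ref{lem:component}(1) gives $|\theta_\rho(g)|\le\ord_\rho\zeta_K$, so Proposition~\ref{prop:density} applies to the sum.

\smallskip\noindent\emph{Zeros of small height.}
Put $T_0=|G|^4$. Since $T_0+3\le|G|^5$, we have $\cL(T_0+3)\le4\cL$. For $\rho\ne\beta_1$ with $|\gamma|\le T_0$, Proposition~\ref{prop:zero-free} gives $1-\beta\ge c_1/(4\cL)$. Once $A\ge32c_4$, it follows that
\[
 |W(1-\rho)|\le e^{-(1-\beta)u/2}\le e^{-c_1A/16}\,e^{-2c_4(1-\beta)\cL(T_0)}.
\]
By \eqref{eq:density}, these zeros contribute $O(|G|^3Be^{-c_1A/16})$. This is $O(B/A)$ when $A_0$ is large.

\smallskip\noindent\emph{Zeros of large height.}
Suppose that $T<|\gamma|\le2T$ with $T\ge T_0$. Then
\[
 e^{-(1-\beta)u/2}\le e^{-2c_4(1-\beta)\cL}
 \le(2T)^{2c_4m}e^{-2c_4(1-\beta)\cL(2T)}.
\]
Also $(4\ell/(uT))^\ell\ll A^{-1}(2T)^{-\ell}$. By \eqref{eq:weight}, \eqref{eq:density}, and the choice of $\ell$, these zeros contribute $O(A^{-1}|G|^2BT^{-2}\log T)$. The sum over $T=T_0,2T_0,4T_0,\ldots$ is $O(B/A)$.

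\smallskip\noindent\emph{The exceptional zero.}
If $\beta_1$ exists, then
\[
 1-\chi_1(g)W(1-\beta_1)\ge1-e^{-AB/2}\ge B/2,
\]
because $A\ge2$ and $B\le1$. Whether or not $\beta_1$ exists, \eqref{eq:explicit} now gives
\begin{equation}
 S\ge\frac B2-O\left(\frac BA+x^{-1/2}\log\D\right).
 \label{eq:S-lower}
\end{equation}

\smallskip\noindent\emph{Unwanted prime powers.}
For a given power $p^v$ of a rational prime, the terms of $S$ with $\Nm\p^i=p^v$ sum to at most $n_Kp^{-v}\log p$. They vanish unless $x^{1/2}\le p^v\le x$. The terms with $v\ge2$ therefore contribute $O(n_Kx^{-1/4})$, and those with $v=1$ and $p\mid D_K$ contribute $O(n_Kx^{-1/2}\log D_K)$.

By \eqref{eq:L-lower}, $n_K\le Q^{1/2}$ and $\log\D\le n_K\cL\ll Q$. These two contributions and the last error in \eqref{eq:S-lower} are thus $O(Q^{2-A/4})$. By \eqref{eq:B}, this is $O(B/A)$ when $A_0$ is large.

The remaining terms of $S$ have sum at least $B/2-O(B/A)>0$. Each nonzero one comes from an unramified prime of degree one with Frobenius class $C$ and norm at most $x$. Hence
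\[
 P(C)\le x=\D^{\,2A_0(\log|G|)/\tau(G)}.
 \qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Theorem~\ref{thm:group} gives $(\log|G|)/\tau(G)\ll|G|^{-\delta_0/2}$, so the first assertion follows from Theorem~\ref{thm:analytic} with $\delta=\delta_0/2$. Both $S_n$ and $A_n$ contain a copy of $S_{n-2}$. For either group, \eqref{eq:monotone} gives $\tau(G)\ge y(n-2)\ge y(n)/n$. Since $e\sqrt3<5$,
\[
 \frac{\log|G|}{\tau(G)}\le\frac{n^2(\log n)(e\sqrt3)^n}{\sqrt{n!}}\ll\frac{5^n}{\sqrt{n!}}.
 \qedhere
\]
\end{proof}

The argument also removes, at the price of a logarithm, the requirement in the method of Weiss that the abelian subgroup meet the class.

\begin{corollary}
If $A$ is any abelian subgroup of $G$, then $P(C)\le\D^{\,c''(\log|G|)/|A|}$ for every class $C$. If $N$ is any nilpotent subgroup, the same bound holds with $|N|^{1/2}$ in place of $|A|$.
\end{corollary}

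\begin{proof}
Combine Theorem~\ref{thm:analytic}, Lemma~\ref{lem:nilpotent}, and \eqref{eq:monotone}.
\end{proof}

\section{Limits of the group-theoretic bound}
\label{sec:limits}

Every irreducible character $\chi$ is a Heilbronn character. If $\chi_H$ has a linear constituent $\psi$, then $\chi$ occurs in $\Ind_H^G\psi$, so $|G:H|\ge\chi(1)$. Thus $\tau(G)\le|G|/\chi(1)$. The group $S_n$ has at most $2^n$ irreducible characters, so one of them has degree at least $2^{-n/2}\sqrt{n!}$. Together with Theorem~\ref{thm:group}, this gives
\[
 (e\sqrt3)^{-n}\sqrt{n!}\le\tau(S_n)\le2^{n/2}\sqrt{n!}.
\]
The power $1/2$ of $n!$ in Theorem~\ref{thm:group} is therefore best possible.

For general groups the power $1/2$ is not attainable. Let $G=\operatorname{PSL}_2(p)$ for a prime $p>60$, and let $\chi$ be an irreducible character of degree $p-1$. Its restriction to a Sylow $p$-subgroup $U$ does not contain the trivial character. By Dickson's classification of the subgroups of $G$, the commutator subgroup of every subgroup of order greater than $p+1$ contains a conjugate of $U$. So $\chi$ has no linear constituent on such a subgroup, and $\tau(G)\le p+1$. Hence $\delta_0\le1/3$. We do not know whether $\tau(G)\ge|G|^{1/3-o(1)}$ holds for all finite groups.

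\end{document}
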